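\documentclass{article}
\usepackage[top=3cm,bottom=3cm,left=2cm,right=2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\g}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Er}{\mathcal{E}}
\newcommand{\Wr}{\mathcal{W}}
\newcommand{\Ur}{\mathcal{U}}
\newcommand{\Cr}{\mathcal{C}}
\newcommand{\Lr}{\mathcal{L}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\vPhi}{\vec{\Phi}}
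\newcommand{\vPsi}{\vec{\Psi}}
\newcommand{\vTheta}{\vec{\Theta}}
\newcommand{\vXi}{\vec{\Xi}}
\newcommand{\vII}{\vec{\mathrm{I\!I}}}
\newcommand{\vH}{\vec{H}}

\title{Existence and regularity of minimizers for generalized Willmore energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a generalized Willmore energy in even dimension $n\geq 4$ attains its infimum, at a real-analytic immersion, in every regular homotopy class on which it is coercive. The codimension is arbitrary, and the domain is any closed manifold without non-separating $(n-1)$-spheres, for instance any simply connected one. This applies to the sum of the Graham--Reichert functional and $\lambda\int|\vII^\circ|^n$, for every $\lambda$ above the threshold below which the infimum is $-\infty$. We also prove, in every even dimension $n\geq4$, that all critical points in the space of weak immersions of class $W^{\frac n2+1,2}$ are real-analytic in suitable coordinates.
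\end{abstract}

\section{Introduction}

One of the main reasons to introduce a curvature energy for immersions is to single out a best shape in each topological class. If the energy is conformally invariant, the direct method runs into two difficulties. A minimizing sequence may concentrate part of the topology at a point. Moreover, the Euler--Lagrange system is critical, so that elliptic theory does not provide the regularity of its weak solutions.\\

In dimension $n=2$, both difficulties have been overcome for the Willmore energy. Simon \cite{Si} proved the existence of a smooth minimizing torus and reduced the case of higher genus to a strict inequality for connected sums. Bauer--Kuwert \cite{BK} established this inequality and obtained a minimizer of every genus. Parametric proofs were later given by Kuwert--Li \cite{KL} and Rivi\`ere \cite{Ri14}. The smoothness of all weak critical points is due to Rivi\`ere \cite{Ri08}.\\

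In higher even dimensions, conformally invariant analogues of the Willmore energy were constructed by Guven \cite{Gu}, Graham--Reichert \cite{GR}, Zhang \cite{Zh} and Blitz--Gover--Waldron \cite{BGW}. The energy of \cite{GR} exists in every even dimension and every codimension. It comes from the area expansion of minimal submanifolds of hyperbolic space. If $\vII$ is the second fundamental form and $\vH$ is its trace, this energy reads in dimension $4$
\[
\Er_{GR}(\vPhi)=\int_\Sigma\Big(|\g\vH|^2-|\vH\cdot\vII|^2+\frac7{16}|\vH|^4\Big)\,d\vol .
\]
Throughout the paper, $n=2m\geq4$ and $d>n$. We give the tensor $\g^k\vII$ the weight $k+1$.

\begin{defi}\label{def:energy}
A \emph{scale-invariant energy} is a functional on immersions $\vPhi\colon\Sigma^n\to\R^d$ of the form
\[
\Wr(\vPhi)=\int_\Sigma L_{\vPhi}\,d\vol,\qquad L_{\vPhi}=|\g^{m-1}\vII|^2+P(\vII,\ldots,\g^{m-2}\vII),
\]
where $P$ is a linear combination of complete contractions of total weight $n$ with at least four factors. It is a \emph{generalized Willmore energy} if $\Wr(T\circ\vPhi)=\Wr(\vPhi)$ whenever $\Sigma$ is closed and $T$ is a M\"obius transformation whose pole is not in $\vPhi(\Sigma)$.
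\end{defi}

Integration by parts and the Gauss, Codazzi and Ricci equations bring any integral of complete contractions of weight $n$ to the form $\int (a|\g^{m-1}\vII|^2+P)$. Thus the definition only normalizes the energies whose Euler--Lagrange operator has leading term $\Delta^m\vH$, such as those of \cite{GR}. By invariance, a generalized Willmore energy is defined for all immersions of closed manifolds into $\s^d=\R^d\cup\{\infty\}$.\\

The variational study of these functionals was initiated by Martino--Rivi\`ere \cite{MR1,MR2}. They work in the space $\I_{m-1,2}(\Sigma;\R^d)$ of \emph{weak immersions}. These are the maps of class $W^{m+1,2}$ whose induced metric is uniformly equivalent to a smooth one. The size of such a map is measured by
\[
\Er_n(\vPhi)=\sum_{k=0}^{m-1}\int_\Sigma|\g^k\vII|^{\frac n{k+1}}\,d\vol .
\]
They construct harmonic coordinates when $\Er_n$ is small \cite{MR1}, and describe the weak limits of sequences with bounded $\Er_n$ \cite{MR2}. Bernard--Lan--Martino--Rivi\`ere \cite{BLMR} then proved the analyticity of weak critical points for a class of energies in dimension $4$. A weak limit may lose topology, and to our knowledge no counterpart of the theorem of Simon and Bauer--Kuwert was known in any dimension $n>2$. The goal of this work is to prove one in all even dimensions.\\

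A lower bound on the energy has to be assumed, since $\Er_{GR}$ itself is unbounded from below \cite{GR}. Let $\vII^\circ$ be the trace-free part of $\vII$, and consider the conformal invariant $\Ur(\vPhi)=\int_\Sigma|\vII^\circ|^n\,d\vol$. We say that $\Wr$ is \emph{coercive} on a set $\Cr$ of immersions if
\begin{equation}\label{eq:coercive}
\inf_{\Cr}\,(\Wr-\eps_0\,\Ur)>-\infty\qquad\text{for some }\eps_0>0 .
\end{equation}
We can now state the main theorem.

\begin{theorem}\label{th:existence}
Let $\Wr$ be a generalized Willmore energy. Let $\Sigma$ be a closed connected $n$-manifold in which every embedded $(n-1)$-sphere separates. Let $\Cr$ be a non-empty union of regular homotopy classes of smooth immersions $\Sigma\to\s^d$, on which $\Wr$ is coercive. Then $\Wr$ attains its infimum on $\Cr$, and the minimizers are real-analytic in graph coordinates. If $\Cr$ is the set of all immersions of $\Sigma$, this minimum is also the infimum of $\Wr$ on $\I_{m-1,2}(\Sigma;\R^d)$.
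\end{theorem}

In the family $\Wr+\lambda\,\Ur$, this decides the existence of a minimizer for all values of $\lambda$ but one.

\begin{corollary}\label{cor:lambda}
Let $\Wr$ be any generalized Willmore energy, and let $\Sigma$ and $\Cr$ be as above, without assuming \eqref{eq:coercive}. There is $\lambda_*\in[-\infty,\lambda_0]$, with $\lambda_0<\infty$ depending only on $\Wr$, such that $\Wr+\lambda\,\Ur$ is unbounded from below on $\Cr$ for $\lambda<\lambda_*$, and has a smooth minimizer in $\Cr$ for $\lambda>\lambda_*$.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item A non-separating sphere produces an infinite cyclic free factor in $\pi_1(\Sigma)$. The theorem therefore covers all manifolds with $b_1=0$, including exotic spheres, as well as the tori $\mathbb T^n$. We do not settle the case of manifolds such as $\s^1\times\s^{n-1}$, nor the case $\lambda=\lambda_*$.
\item No smallness of the energy is assumed, and the minimizer lies in the prescribed class. If $d\geq n+2$, the regular homotopy classes in $\s^d$ are those in $\R^d$, by general position.
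\end{enumerate}
\end{remark}

Our second result deals with the other difficulty, and does not require conformal invariance.

\begin{theorem}\label{th:regularity}
Let $\Wr$ be a scale-invariant energy. Let $\vPhi\in\I_{m-1,2}(\B_1;\R^d)$ satisfy $\frac d{dt}\big|_{t=0}\Wr(\vPhi+t\varphi)=0$ for all $\varphi\in C^\infty_c(\B_1;\R^d)$. Then near every point there is a bi-Lipschitz chart $f$ of class $W^{m+1,2}$ such that $\vPhi\circ f^{-1}$ is a real-analytic immersion.
\end{theorem}

The obstacle in Theorem \ref{th:regularity} is that a test function $\varphi\in W^{m+1,2}$ need not be Lipschitz, while $d\varphi$ is paired with a quantity that is only integrable. We construct a test function whose differential is an infinitesimal rotation of $d\vPhi$, up to a bounded error. The energy only sees the derivatives of this rotation. The error is bounded because $\vII$ lies in the Lorentz space $L^{(n,2)}$, which is the observation behind \cite{MR1}. The invariances of the energy are also the key to \cite{Ri08,BLMR}, where they enter through conservation laws.\\

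The proof of Theorem \ref{th:existence} has three parts.
\begin{enumerate}
\item We improve a minimizing sequence by the gradient flow, using estimates in the style of \cite{KS,Ma}. At its smallest scale, the sequence then converges smoothly to a complete critical immersion with almost planar ends.
\item We show that whatever is attached to these ends is regularly homotopic to a round sphere. Otherwise, we could slide it to a non-umbilic point and glue it there with a definite gain of energy. The gain follows the idea of Bauer--Kuwert \cite{BK}, which Wu--Yan \cite{WY} adapted to dimension $4$. We need it in all even dimensions and within a fixed regular homotopy class.
\item We remove the singularities at the ends by a hole-filling comparison, as Simon \cite{Si} does for surfaces.
\end{enumerate}

\subsubsection*{Organization of the paper.} Section \ref{sec:prelim} contains the interpolation inequalities and the subcritical regularity theory. Theorem \ref{th:regularity} is proved in Section \ref{sec:regularity}. Section \ref{sec:sums} is devoted to connected sums, and Section \ref{sec:limit} to the limit of minimizing sequences. Theorem \ref{th:existence} and Corollary \ref{cor:lambda} are proved in Section \ref{sec:existence}.

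\section{Analytic and geometric preliminaries}\label{sec:prelim}

In this section, we collect the estimates that hold for every scale-invariant energy $\Wr$.\\

\emph{Notations:}
\begin{enumerate}
\item All constants may depend on $n$, $d$ and $\Wr$. We omit $d\vol$ in integrals.
\item $\B_r$ is the ball of radius $r$ about the origin in $\R^n=\R^n\times\{0\}\subset\R^d$, and $\iota(y)=y/|y|^2$. We fix a smooth radial function $\chi\colon\R^n\to[0,1]$ with $\chi=0$ on $\B_2$ and $\chi=1$ outside $\B_3$.
\item $\g$ is the connection on tensors with values in the normal bundle, $D$ is the flat derivative, and $e(\Sigma)$ is the Euler characteristic.
\item A \emph{closed immersion} is a smooth immersion of a closed connected $n$-manifold. We say that $\vPhi$ \emph{contains} $\vPsi|_K$ if $\vPhi\circ j=\vPsi$ for some embedding $j$ of a neighbourhood of $K$.
\end{enumerate}

\subsection{Interpolation and coercivity}

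\begin{lemma}\label{lm:interpolation}
Let $l\geq1$, $w=2l+2$ and $\eta>0$. Every closed immersion into $\R^d$ satisfies
\[
\sum_{j<l}\int|\g^j\vII|^{\frac w{j+1}}\leq\eta\int|\g^l\vII|^2+C(l,\eta)\int|\vII|^w .
\]
The same bound holds for $|\int Z|$, if $Z$ is a complete contraction of weight $w$ with at least four factors.
\end{lemma}

\begin{proof}
Hamilton's inequality \cite[Theorem 12.1]{Ha} states that $\|\g Y\|_{L^r}^2\leq C(n,r)\|Y\|_{L^p}\|\g^2Y\|_{L^q}$ on any closed manifold, if $r\geq 2$ and $\frac2r=\frac1p+\frac1q$. So the numbers $a_j=\|\g^j\vII\|_{L^{w/(j+1)}}$ satisfy $a_j^2\leq Ca_{j-1}a_{j+1}$ for $0<j<l$. Hence $a_j\leq Ca_0^{1-j/l}a_l^{j/l}$, and Young's inequality gives the first bound. The contraction $Z$ has at most $2l-2$ derivatives in total. After integrating by parts, no factor has more than $l-1$ of them, and we apply Young's inequality again.
\end{proof}

\begin{lemma}\label{lm:coercive}
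There is $\lambda_0>0$ such that every closed immersion $\vPhi\colon\Sigma\to\R^d$ satisfies
\[
|\Wr(\vPhi)|+|e(\Sigma)|\leq C\,\Er_n(\vPhi),\qquad \Er_n(\vPhi)\leq C\big(\Wr(\vPhi)+\lambda_0\,\Ur(\vPhi)+\lambda_0|e(\Sigma)|\big).
\]
\end{lemma}

\begin{proof}
By the Gauss equation, the Chern--Gauss--Bonnet integrand is a combination of complete contractions of $n$ copies of $\vII$. This and Young's inequality give the first bound. The integrand equals $c|\vH|^n$ with $c>0$ when $\vII^\circ=0$, so it is at least $c'|\vII|^n-C|\vII^\circ|^n$ with $c'>0$. Thus $\int|\vII|^n\leq C(\Ur(\vPhi)+|e(\Sigma)|)$. We conclude by Lemma \ref{lm:interpolation} with $l=m-1$.
\end{proof}

\subsection{Graphs}

Let $u$ be a Lipschitz map of class $W^{m+1,2}$ from a domain of $\R^n$ to $\R^{d-n}$, and let $J(u)$ be the integral of $L$ over its graph. We give $D^{k+1}u$ the weight $k$. By a monomial, we mean a product of factors $D^{k+1}u$ with $1\leq k\leq m$, multiplied by an analytic function of $Du$. The integrand of $J$ is
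\begin{equation}\label{eq:graph}
\mathsf a(Du)[D^{m+1}u,D^{m+1}u]+\big(\text{monomials of weight $n$ with at least three factors}\big),
\end{equation}
where $\mathsf a(Du)$ is positive definite and $\mathsf a(0)$ is the Euclidean product. A critical point of $J$ solves
\begin{equation}\label{eq:EL}
\int\mathsf a(Du)[D^{m+1}u,D^{m+1}\psi]=\sum_{j=0}^m\int G_j\cdot D^{j+1}\psi\qquad\forall\psi\in C_c^\infty ,
\end{equation}
where $G_j$ is a sum of monomials of weight $n-j$ with at least two factors. In particular, $G_m$ does not involve $D^{m+1}u$.

\begin{lemma}\label{lm:subcritical}
Let $u$ solve \eqref{eq:EL} in $\B_1$. Assume that $|Du|\leq M$ and that, for some $\gamma>0$,
\begin{equation}\label{eq:Morrey}
\sum_{k=1}^m\|D^{k+1}u\|_{L^{n/k}(B)}\leq Mr^\gamma\qquad\text{for every ball $B\subset\B_1$ of radius $r$.}
\end{equation}
Then $u$ is real-analytic, and $|D^ju|\leq C(j,M,\gamma)$ in $\B_{1/2}$ for all $j\geq1$.
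\end{lemma}

\begin{proof}
By Morrey's lemma, $\mathsf a(Du)$ is H\"older continuous. We use the interior $L^p$ theory of strongly elliptic systems, see \cite{DK}: if the right-hand side of \eqref{eq:EL} lies in $W^{-m-1,p}$ with $2\leq p<\infty$, then $u\in W^{m+1,p}$. All the spaces below are local, and each step comes with an estimate.\\

\textit{Step 1: $u\in W^{m+1,p}$ for some $p>2$.} Let $G$ have compact support and satisfy $\int_B|G|^s\leq Cr^{2\gamma}$ on all balls of radius $r$, where $s\geq1$. By Adams' theorem \cite{Ad}, if $0<\alpha s<n$, the Riesz potential $I_\alpha G$ lies in $L^p$ for some $p$ with $\frac1p<\frac1s-\frac\alpha n$. For $j<m$, we apply this to $G_j$ with $s=\frac n{n-j}$ and $\alpha=m-j$. The corresponding term of \eqref{eq:EL} thus lies in $W^{-m-1,p}$ for some $p>2$. Applied to $D^{k+2}u$ with $\alpha=1$, the theorem shows that $D^{k+1}u$ is integrable to a power larger than $n/k$ when $k<m$. Hence $G_m\in L^p$ for some $p>2$.\\

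\textit{Step 2: $u\in W^{m+1,p}$ for all $p<\infty$.} Suppose that $u\in W^{m+1,p}$ with $\sigma=m-\frac np>0$, and set $\sigma'=\sigma+\min(\sigma,1)$. Then $D^{k+1}u\in L^s$ whenever $\frac ns>(k-\sigma)_+$. Each monomial has at least two factors, so $G_j\in L^s$ whenever $\frac ns>(n-j-\sigma')_+$. By the Sobolev embedding and the $L^p$ theory, $u\in W^{m+1,q}$ whenever $\frac nq>(m-\sigma')_+$. Finitely many iterations prove the assertion.\\

\textit{Step 3: Conclusion.} Suppose that $u\in W^{m+1+i,p}$ for all $p<\infty$. Then $G_j\in W^{i,p}$, $G_m\in W^{i+1,p}$ and $\mathsf a(Du)\in C^{i+1}$. Differentiating the system, we get $u\in W^{m+2+i,p}$. So $u$ is smooth. A smooth solution of an analytic elliptic system is analytic \cite{Mo}.
\end{proof}

\section{Regularity of weak critical points}\label{sec:regularity}

In this section, we prove Theorem \ref{th:regularity} by establishing the decay \eqref{eq:Morrey}. We use the scale-invariant seminorm
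\[
[h]_U=\Big(\sum_{k=1}^m\|D^kh\|^n_{L^{n/k}(U)}\Big)^{1/n}.
\]
It satisfies $[h]_U^n+[h]_V^n\leq[h]_{U\cup V}^n$ for disjoint sets. On $\B_4$ it is equivalent to $\|Dh\|_{W^{m-1,2}}$, and it controls $\|Dh\|_{L^{(n,2)}}$ by the Sobolev--Lorentz embedding, see \cite[Section 2]{MR1}. Let $X=W^{m,2}\cap L^\infty(\B_4)$. By the Leibniz rule and H\"older's inequality, $X$ is an algebra, it is stable under composition with smooth functions, and its elements are multipliers of $W^{m-1,2}$.

We also use the Bogovski\u{\i} operator $\mathsf T$ of \cite{CM}, built from a bump function supported in $\B_1$. It lowers the degree of a form by one and preserves the property of being supported in $\overline{\B_r}$, for $r\geq1$. On forms supported in $\B_4$, it is bounded from $W^{k,2}$ to $W^{k+1,2}$, and
\[
|\mathsf T\alpha|\leq C\,I_1|\alpha|,\qquad \alpha=d\mathsf T\alpha+\mathsf Td\alpha\quad\text{for $1$-forms }\alpha .
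\]
By O'Neil's inequality \cite{ON}, it maps $L^{(\frac n2,1)}$ to $L^{(n,1)}$, and $L^{(n,1)}$ to $L^\infty$.

Given a weak immersion, we set $F=D\vPhi$. This field takes its values in a compact set of injective matrices, on which the constants of this section may depend. We denote by $\pi$ the orthogonal projection onto the range of $F$, and we set $\pi^\perp=1-\pi$.

\begin{proposition}\label{pr:hole}
Let $\vPhi\in\I_{m-1,2}(\B_4;\R^d)$ be critical, with $[F]_{\B_4}\leq\eps\leq1$. Set $a=[\pi]_{\B_4}$ and $b=[\pi]_{\B_4\setminus\B_2}$. Then
\[
[\pi]_{\B_2}^2\leq C\,a\,(b+\eps a).
\]
\end{proposition}

\begin{proof}
Set $\kappa=b+\eps a$ and $\zeta=1-\chi$. Since $\pi$ is a smooth function of $F$, we have $a\leq C\eps$, and so $a^2\leq C\kappa$.\\

\textit{Step 1: The rotation field.} The $1$-form $\omega=(d\pi)\pi-\pi\,d\pi$ takes its values in $\mathfrak{so}(d)$. From $\pi F=F$ and $\pi(d\pi)\pi=0$, we get $\omega_iF_j=(\partial_i\pi)F_j=\vII_{ij}$, which is symmetric in $i,j$. This gives the first of the identities
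\begin{equation}\label{eq:omega}
\omega\wedge d\vPhi=0,\qquad [\omega,\pi]=d\pi,\qquad d\omega=-2\,d\pi\wedge d\pi ,
\end{equation}
and the other two follow from the definition of $\omega$. Define $\Omega=\mathsf T(\zeta\omega)$ and $\theta=\mathsf Td(\zeta\omega)$, so that $d\Omega=\zeta\omega-\theta$. In each of the spaces $W^{m-2,2}$ and $L^{(\frac n2,1)}$, the norm of $d\zeta\wedge\omega$ is at most $Cb$ and the norm of $\zeta\,d\omega$ is at most $Ca^2$. For the latter space, this uses $d\pi\in L^{(n,2)}$. Hence
\begin{equation}\label{eq:Omega}
\|\Omega\|_{W^{m,2}}\leq Ca,\qquad\|\theta\|_{W^{m-1,2}}+\|\theta\|_{L^{(n,1)}}\leq C\kappa,\qquad d\Omega\wedge d\vPhi=-\theta\wedge d\vPhi .
\end{equation}

\textit{Step 2: The test function.} The field $\Omega$ may be unbounded. We thus consider its mollification $\Omega_\delta=\rho_\delta*\Omega$ for $\delta<\frac14$, and we set
\[
\varphi_\delta=\mathsf T(\Omega_\delta\,d\vPhi),\qquad\xi_\delta=-\mathsf T(d\Omega_\delta\wedge d\vPhi),\qquad\text{so that}\qquad d\varphi_\delta=\Omega_\delta\,d\vPhi+\xi_\delta .
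\]

\begin{claim}\label{cl:xi}
It holds $\limsup_{\delta\to0}\|\xi_\delta\|_X\leq C\kappa$.
\end{claim}

\begin{proof}
The forms $d\Omega_\delta\wedge d\vPhi$ converge to $-\theta\wedge d\vPhi$ in $W^{m-1,2}$. This gives the bound in $W^{m,2}$. For the uniform bound, we write $d\Omega_\delta\wedge d\vPhi=-\rho_\delta*(\theta\wedge d\vPhi)+c_\delta$, where
\[
c_\delta(x)=\int\rho_\delta(h)\,d\Omega(x-h)\wedge\big(d\vPhi(x)-d\vPhi(x-h)\big)\,dh .
\]
The first term is bounded by $C\kappa$ in $L^{(n,1)}$, so its image under $\mathsf T$ is bounded by $C\kappa$ in $L^\infty$. The second term is supported in $\B_{7/2}$, where $|c_\delta|\leq Cf_1f_2$ with
\[
f_1^2=\rho_\delta*|d\Omega|^2,\qquad f_2(x)^2=\int\rho_\delta(h)\,|F(x)-F(x-h)|^2\,dh .
\]
We have $\|f_1\|_{L^n}\leq Ca$ and $\|f_1\|_{L^\infty}\leq Ca/\delta$. On $\B_{7/2}$, the difference $F-F(\cdot-h)$ is bounded by $C\eps\delta$ in $L^n$ and by $C\eps$ in $W^{1,n}$. By the Gagliardo--Nirenberg and Minkowski inequalities, $\|f_2\|_{L^n}\leq C\eps\delta$ and $\|f_2\|_{L^{2n}}\leq C\eps\delta^{1/2}$. Splitting the Riesz kernel at distance $\delta$, we obtain
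\[
\|I_1|c_\delta|\|_{L^\infty}\leq C\delta^{1/2}\|c_\delta\|_{L^{2n}}+C\delta^{-1}\|c_\delta\|_{L^{n/2}}\leq C\eps a.\qedhere
\]
\end{proof}

\textit{Step 3: The first variation.} We extend the Lagrangian to fields $F$ that need not be gradients. For this, we set $g_{ij}=F_i\cdot F_j$ and $\vII_{ij}=(\partial_i\pi)F_j$, and we define $\g$ by $\pi^\perp\partial$ and the Christoffel symbols of $g$. The density $\Lr(F)=L\sqrt{\det g}$ does not change if $F$ is multiplied by a constant rotation. It has the form
\[
\Lr(F)=\mathsf b(F)[D^m\pi,D^m\pi]+\mathcal R,\qquad\mathsf b(F)[Y,Y]=|\pi^\perp YF|_g^2\sqrt{\det g}.
\]
Here $\mathcal R$ is a sum of products of derivatives of $\pi$ and $F$, of orders between $1$ and $m$ and of total order $n$, with coefficients smooth in $F$. Each product has at least three factors, and at least two of them are derivatives of $\pi$.

Let $\Lr'$ be the linearization of $\Lr$ at $F$. By mollification and dominated convergence, $\int\Lr'[D\varphi]=0$ for every compactly supported $\varphi$ with $D\varphi\in X$. For $\varphi=\varphi_\delta$, this reads
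\[
\int\Lr'[\Omega_\delta F]=-\int\Lr'[\xi_\delta].
\]
Every term of $\Lr'[\xi_\delta]$ retains a derivative of $\pi$, so the right-hand side is bounded by $Ca\|\xi_\delta\|_X$. In the direction $\Omega_\delta F$, the variation of $\pi$ is $[\Omega_\delta,\pi]$. By invariance under constant rotations, the terms in which $\Omega_\delta$ is not differentiated cancel pointwise. What remains is $2\,\mathsf b(F)\big[D^m\pi,[D^m\Omega_\delta,\pi]\big]$ plus products of at least three derivatives, among which one of $\Omega_\delta$ and one of $\pi$. The integrals of these products are bounded by $C\eps a^2$. Letting $\delta\to0$ and using Claim \ref{cl:xi}, we find
\begin{equation}\label{eq:tested}
\Big|\int\mathsf b(F)\big[D^m\pi,[D^m\Omega,\pi]\big]\Big|\leq Ca\kappa .
\end{equation}

\textit{Step 4: Conclusion.} By \eqref{eq:omega}, we have $[d\Omega,\pi]=\zeta\,d\pi-[\theta,\pi]$. Differentiating $m-1$ times and using \eqref{eq:Omega}, we get $\|[D^m\Omega,\pi]-\zeta D^m\pi\|_{L^2}\leq C\kappa$. So \eqref{eq:tested} yields
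\[
\int_{\B_2}|\pi^\perp(D^m\pi)\pi|^2\leq Ca\kappa .
\]
The block $\pi(D^m\pi)\pi^\perp$ is the transpose of this one. Differentiating $\pi^2=\pi$ shows that the two diagonal blocks of $D^m\pi$ are bounded by $Ca^2$ in $L^2$. Therefore $\|D^m\pi\|^2_{L^2(\B_2)}\leq Ca\kappa$. Finally, the Sobolev inequality for the compactly supported field $\zeta D\pi$ gives $[\pi]_{\B_2}\leq C\|D^m\pi\|_{L^2(\B_2)}+Cb$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:regularity}]
Fix $\eps>0$ small, and work in a ball about a given point $x_0$ on which $[F]\leq\eps$. After rescaling, Proposition \ref{pr:hole} applies to every smaller ball. If $b\leq\eps a$, it gives $[\pi]_{\B_2}\leq a/2$. Otherwise, $[\pi]_{\B_2}^n\leq a^n-b^n\leq(1-\eps^n)a^n$. By iteration, there is $\gamma>0$ such that $[\pi]_B\leq Cr^\gamma$ for all balls $B$ of radius $r$ near $x_0$. In particular, $\pi$ is continuous.

We may assume that the range of $\pi(x_0)$ is $\R^n$. Let $f=\pi(x_0)\vPhi$. Near $x_0$, the matrix $Df$ stays in a compact set of invertible matrices, and $\|D^2f\|_{L^n}$ is as small as we wish. Given two points $x,y$ near $x_0$, let $M$ be the average of $Df$ on the ball of centre $x$ and radius $2|x-y|$. By the Poincar\'e and Morrey inequalities, $M$ is close to that compact set and
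\[
|f(x)-f(y)-M(x-y)|\leq C\|D^2f\|_{L^n}|x-y|.
\]
So $f$ is bi-Lipschitz near $x_0$, and $\vPhi\circ f^{-1}$ is the graph of a map $u$. The matrix $Du\circ f$ is a smooth function of $\pi$. By the chain rule, $D^{k+1}u\circ f$ is a sum of products of derivatives of $\pi$ and $F$ of total order $k$, with bounded coefficients, and each product contains a derivative of $\pi$. Thus $u\in W^{m+1,2}$ satisfies \eqref{eq:Morrey} on a small ball. For $\psi\in C^\infty_c$, the map $\psi\circ f$ is Lipschitz and of class $W^{m+1,2}$, hence an admissible variation of $\vPhi$. So $u$ solves \eqref{eq:EL}, and Lemma \ref{lm:subcritical} applies.
\end{proof}

\section{Connected sums}\label{sec:sums}

In this section, we prove the strict inequality for connected sums. From now on, $\Wr$ is a generalized Willmore energy. Subtracting a multiple of the Chern--Gauss--Bonnet integrand from $P$ does not affect Theorem \ref{th:existence}. So we assume that
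\begin{equation}\label{eq:normalization}
\Wr\text{ vanishes on round $n$-spheres.}
\end{equation}
For closed immersions into $\s^d$, we write $\vPhi\sim\vPsi$ if they are regularly homotopic up to a diffeomorphism of the domains and a M\"obius transformation. We set
\[
\beta(\vPhi)=\inf\{\Wr(\vPsi):\vPsi\sim\vPhi\}.
\]

\subsection{Cutting and gluing}

Suppose that a closed immersion $\vPhi$ contains a neighbourhood of a round $(n-1)$-sphere in a round $n$-sphere of $\s^d$, and that this $(n-1)$-sphere separates the domain. We cut along it, and close each of the two pieces with the round disc that continues it. This gives two closed immersions $\vPhi_1$ and $\vPhi_2$. We say that $\vPhi$ \emph{splits} into $\vPhi_1$ and $\vPhi_2$.

\begin{lemma}\label{lm:local}
\begin{enumerate}
\item If $\vPhi$ splits into $\vPhi_1$ and $\vPhi_2$, then $\Wr(\vPhi)=\Wr(\vPhi_1)+\Wr(\vPhi_2)$.
\item Let $\vPhi_s$ be a regular homotopy of closed immersions into $\s^d$. Assume that it is constant outside a compact set $K$, and that $\vPhi_s(K)\subset\R^d$. Then $\Wr(\vPhi_s)-\int_KL_{\vPhi_s}$ does not depend on $s$.
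\end{enumerate}
\end{lemma}

\begin{proof}
In both cases, we choose a M\"obius transformation $T$ whose pole avoids all the images, and compute the energies after composing with $T$. The first assertion follows from \eqref{eq:normalization}, because the two discs form a round sphere. For the second one, we must show that $\int L_{T\circ\vPhi}$ and $\int L_{\vPhi}$ have the same first variation along fields supported in $K$. By a partition of unity, we may assume that the field is supported in a small disc. On such a disc, the immersion extends to an immersion of $\s^n$ into a small ball of $\R^d$ avoiding the pole. The equality then follows from the invariance of $\Wr$.
\end{proof}

A \emph{frame} of $\vPsi$ at a point $x$ is a M\"obius transformation $T$ such that $T\circ\vPsi$ sends $x$ to $0$, with tangent plane $\R^n$. Two frames at $x$ differ by a map
\begin{equation}\label{eq:frames}
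y\mapsto r\,O\,\iota(\iota(y)+z),\qquad r>0,\quad O\in O(n)\times O(d-n),\quad z\in\R^d .
\end{equation}
In a frame, the immersion is near $x$ the graph of a map $u=O(|y|^2)$. If $r=1$, $O=\mathrm{Id}$ and $z\perp\R^n$, the map \eqref{eq:frames} adds $|y|^2z$ to the quadratic part of $u$. So every frame can be deformed into one in which this quadratic part is harmonic.

Let $\vPsi_1,\vPsi_2$ be closed immersions with frames $T_1,T_2$ and graph functions $u_1,u_2$. For small $t>0$, the immersion $t^{-1}T_i\circ\vPsi_i$ contains the graph of $u_i^t=t^{-1}u_i(t\,\cdot)$ over a large ball. We replace $u_i^t$ by $\chi u_i^t$ and remove the flat disc $\B_1$. We then compose the second immersion with $\iota$, and glue it to the first along $\partial\B_1$. The result is denoted by $\vPsi_1\#\vPsi_2$. The construction applies to compact smooth families, with a common value of $t$. Hence the class of $\vPsi_1\#\vPsi_2$ is independent of $t$, and is unchanged by smooth deformations of the immersions, the base points and the frames.

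\begin{lemma}\label{lm:slide}
Let $\vPhi$ split into $\vPhi_1$ and $\vPhi_2$, and let $\vPsi_i\sim\vPhi_i$. For any choice of base points, there are frames such that $\vPsi_1\#\vPsi_2\sim\vPhi$. Moreover,
\begin{equation}\label{eq:subadditive}
\beta(\vPhi)\leq\Wr(\vPsi_1)+\Wr(\vPsi_2).
\end{equation}
If $\vPhi_2$ is equivalent to a round sphere, then $\vPhi\sim\vPhi_1$.
\end{lemma}

\begin{proof}
After a M\"obius transformation, the disc added to $\vPhi_1$ is $\B_1$, and the disc added to $\vPhi_2$ is $\iota(\B_1)$. With the frames $\mathrm{Id}$ and $\iota$, the sum $\vPhi_1\#\vPhi_2$ is obtained from $\vPhi$ by lengthening a flat annulus. So it is equivalent to $\vPhi$. Frames can be carried along regular homotopies and along paths of base points. Since the domains are connected, the first assertion follows.

By Lemma \ref{lm:local}, we have $\Wr(\vPsi_1\#\vPsi_2)=\Wr(\vPsi_1)+\Wr(\vPsi_2)+O(t^2)$, which gives \eqref{eq:subadditive}. Finally, any frame of a round sphere can be deformed into one in which this sphere is $\R^n\cup\{\infty\}$. Taking the sum with it only flattens $\vPhi_1$ near a point.
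\end{proof}

\subsection{The strict inequality}

\begin{proposition}\label{pr:strict}
Let $\vXi_1,\vXi_2$ be two immersed closed discs, neither of which is umbilic at its centre. There exists $\tau>0$ with the following property. If $\vPhi$ splits into $\vPhi_1$ and $\vPhi_2$, and if $\vPsi_i\sim\vPhi_i$ contains $\vXi_i$ for $i=1,2$, then
\[
\beta(\vPhi)\leq\Wr(\vPsi_1)+\Wr(\vPsi_2)-\tau .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lm:slide}, $\vPhi\sim\vPsi_1\#\vPsi_2$ for some frames at the centres of the two discs. The frames at a point form four connected components, so it suffices to treat one pair of components. We fix frames in them such that $u_i=Q_i+O(|y|^3)$, where $Q_i\neq0$ is a harmonic quadratic form with values in $\R^{d-n}$.\\

\textit{Step 1: Superposition of the two graphs.} Let $S\geq4$ and $\chi_S=\chi(S\,\cdot)$. Let $\vPsi_i'$ be the immersion $t^{-1}T_i\circ\vPsi_i$ with $u^t_i$ replaced by $\chi_Su_i^t$. The error terms below are taken as $t\to0$, and depend only on $S$, $u_1$ and $u_2$. Since $m+1\geq3$, we have $D^{m+1}Q_i=0$. By Lemma \ref{lm:local}, \eqref{eq:graph} and scaling,
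\begin{equation}\label{eq:cost}
\Wr(\vPsi_i')=\Wr(\vPsi_i)+\frac{t^2}{S^2}\int_{\R^n}|D^{m+1}(\chi Q_i)|^2+O(t^3).
\end{equation}
Over the annulus $\mathbb A=\{S^{-1}\leq|y|\leq S\}$, the immersions $\vPsi_1'$ and $\iota\circ\vPsi_2'$ contain the graphs of
\[
w_1=t\,\chi_SQ_1+O(t^2),\qquad w_2=t\,(\chi_S\circ\iota)\,\frac{Q_2}{|y|^2}+O(t^2),
\]
with errors measured in $C^{m+1}(\mathbb A)$. The map $w_1$ vanishes near the inner boundary of $\mathbb A$, and $w_2$ vanishes near the outer boundary. We remove the two graphs, together with the round discs attached along these boundaries, and we insert the graph of $w_1+w_2$ over $\mathbb A$. We obtain a closed immersion $\vPsi$, and we assert that
\begin{equation}\label{eq:superposition}
\vPsi\sim\vPhi,\qquad\Wr(\vPsi)-\Wr(\vPsi_1')-\Wr(\vPsi_2')=J(w_1+w_2)-J(w_1)-J(w_2),
\end{equation}
where $J$ is computed on $\mathbb A$. Indeed, deform $\chi_S$ linearly into $\chi$. This changes $w_1$ and $w_2$ only in the interior of $\mathbb A$, and turns $\vPsi$ into $\vPsi_1\#\vPsi_2$. By the second part of Lemma \ref{lm:local}, both sides of the equality change by the same amount. At the end, $w_1$ and $w_2$ have disjoint supports, so the right-hand side vanishes. The left-hand side vanishes by the first part of the same lemma.\\

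\textit{Step 2: The interaction term.} The tensor $D^{m+1}(\chi_SQ_1)=-D^{m+1}((1-\chi_S)Q_1)$ is supported in the set $\{2\leq S|y|\leq3\}$, where $\chi_S\circ\iota=1$. Hence the right-hand side of \eqref{eq:superposition} equals $2t^2B+O(t^3)$, with
\[
B=-\int D^{m+1}\big((1-\chi_S)Q_1\big)\cdot D^{m+1}\Big(\frac{Q_2}{|y|^2}\Big)=-\Big\langle(-\Delta)^{m+1}\frac{Q_2}{|y|^2},\,(1-\chi_S)Q_1\Big\rangle
\]
in the sense of distributions. Since $Q_2$ is trace-free, we have $Q_2(D)\big(|y|^2\log|y|\big)=2Q_2/|y|^2$. In $\R^{2m}$, the function $|y|^2\log|y|$ is a non-zero multiple of a fundamental solution of $\Delta^{m+1}$. Therefore
\[
B=c_n\,\langle Q_1,Q_2\rangle,\qquad c_n\neq0,
\]
where the bracket is the Euclidean product on $\mathrm{Sym}_0^2(\R^n)\otimes\R^{d-n}$. In particular, $B$ does not depend on $S$.\\

\textit{Step 3: Choice of the sign.} We are free to compose the second frame with any $O\in SO(n)\times SO(d-n)$. Since $n\geq3$, the representation $\mathrm{Sym}^2_0(\R^n)$ of $SO(n)$ is absolutely irreducible. So $\mathrm{Sym}_0^2(\R^n)\otimes\R^{d-n}$ is a non-trivial irreducible real representation of the product. The function $O\mapsto\langle Q_1,O\cdot Q_2\rangle$ therefore has mean zero and does not vanish identically. We choose $O$ such that $B<0$. By \eqref{eq:cost} and \eqref{eq:superposition},
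\[
\beta(\vPhi)\leq\Wr(\vPsi_1)+\Wr(\vPsi_2)+t^2\big(2B+C(Q_1,Q_2)S^{-2}\big)+O(t^3).
\]
It remains to take $S$ large and then $t$ small. These choices depend only on $\vXi_1$ and $\vXi_2$.
\end{proof}

\section{Minimizing sequences at their smallest scale}\label{sec:limit}

In this section, we extract a complete critical immersion from a minimizing sequence and describe its ends.

\subsection{Smoothing by the gradient flow}

\begin{lemma}\label{lm:flow}
Let $\vPhi$ be a closed immersion into $\R^d$. Assume that $\Er_n(\vPsi)\leq\Lambda$ for every $\vPsi\sim\vPhi$ with values in $\R^d$ and $\Wr(\vPsi)\leq\Wr(\vPhi)$. Then one such $\vPsi$ satisfies
\[
\max|\vII|=1,\qquad|\g^k\vII|\leq C(k,\Lambda)\quad\text{for all }k.
\]
\end{lemma}

\begin{proof}
We write $Z^w_q$ for any combination of contractions of the tensors $\g^j\vII$, of weight $w$ and with at least $q$ factors. The negative $L^2$ gradient flow of $\Wr$ is the normal flow
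\[
\partial_t\vPhi_t=V=2(-1)^m\Delta^m\vH+Z_3^{n+1},\qquad\vPhi_0=\vPhi .
\]
For normal graphs over $\vPhi$, this is a quasilinear parabolic system of order $n+2$ with scalar principal symbol. As in \cite{KS,Ma}, it has a smooth solution for a short time, which continues as long as all the $\g^k\vII$ stay bounded. The flow decreases $\Wr$, so $\Er_n(\vPhi_t)\leq\Lambda$. Set $\mu(t)=t^{\frac1{n+2}}\max|\vII_{\vPhi_t}|$.

\begin{claim}\label{cl:smoothing}
If $\mu\leq1$ on $[0,t]$, then $|\g^k\vII|\leq C(k,\Lambda)\,t^{-\frac{k+1}{n+2}}$ at time $t$.
\end{claim}

\begin{proof}
By scaling, we may assume that $t=2$, so that $|\vII|\leq1$ on the interval $[1,2]$. Under a normal flow, $\partial_tg=-2\vII\cdot V$ and $\partial^\perp_t\vII=\g^2V+\vII*\vII*V$. Commuting derivatives and using Simons' identity $\g^2\vH=\Delta\vII+Z^3_3$, we get
\[
\partial_t^\perp\g^k\vII=-2(-\Delta)^{m+1}\g^k\vII+Z_3^{k+n+3}.
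\]
Let $E_k=\int|\g^k\vII|^2$ and $w=2(k+m+2)$. Integration by parts gives $E_k'+4E_{k+m+1}=\int Z_4^w$. Since $w\geq n$, Lemma \ref{lm:interpolation} yields
\[
E_k'+E_{k+m+1}\leq C(k)\int|\vII|^w\leq C(k)\Lambda\qquad\text{on }[1,2].
\]
Let $k_i=m-1+i(m+1)$. The function $s\mapsto\sum_{i\leq l}\frac{(s-1)^i}{i!}E_{k_i}(s)$ has derivative at most $C(l)\Lambda$, and its value at $s=1$ is $E_{m-1}\leq\Lambda$. So every $E_{k_i}(2)$ is bounded. By Lemma \ref{lm:interpolation}, each $\g^k\vII$ is then bounded in $L^p$ for arbitrarily large $p$. As $|\vII|\leq1$, the immersion is near each point a graph of small slope over a ball of fixed radius. Morrey's inequality, applied there to $|\g^k\vII|$, gives the claim.
\end{proof}

As long as $\mu\leq1$, the claim gives $|V|\leq Ct^{-\frac{n+1}{n+2}}$. Hence $\max|\vPhi_t|\leq\max|\vPhi|+C_1t^{\frac1{n+2}}$ for some $C_1=C_1(\Lambda)\geq1$. At a point farthest from the origin, we have $|\vII|\,|\vPhi_t|\geq1$. If $\mu$ stayed below $1/(2C_1)$, the flow would exist for all times, and we would get $1\leq\frac12+o(1)$ as $t\to\infty$. So there is a first time at which $\mu=1/(2C_1)$. At this time, a dilation of $\vPhi_t$ has the required properties, by Claim \ref{cl:smoothing}.
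\end{proof}

\begin{proposition}\label{pr:limit}
Let $\vPhi_k$ be closed immersions with $\beta(\vPhi_k)>-\infty$. Assume that $\Er_n(\vPsi)\leq\Lambda$ whenever $\vPsi\sim\vPhi_k$ takes its values in $\R^d$ and $\Wr(\vPsi)\leq\beta(\vPhi_k)+1$. After passing to a subsequence, there are $\vPsi_k\sim\vPhi_k$ with values in $\R^d$, and a complete connected immersion $\vPhi_\infty\colon N\to\R^d$, such that:
\begin{enumerate}
\item $\Wr(\vPsi_k)-\beta(\vPhi_k)\to0$;
\item for every compact $K\subset N$, the immersion $\vPsi_k$ contains $\vPhi_\infty|_K$ when $k$ is large;
\item $\vPhi_\infty$ is critical for compactly supported variations, and $\Er_n(\vPhi_\infty)\leq\Lambda$;
\item either $\vPhi_\infty$ is a round sphere, or it has a non-umbilic point.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply Lemma \ref{lm:flow} to an immersion equivalent to $\vPhi_k$ with energy at most $\beta(\vPhi_k)+\frac1k$. We translate the result $\vPsi_k$ so that a point where $|\vII|=1$ is sent to the origin. The induced metrics have uniformly bounded geometry. By the Cheeger--Gromov and Arzel\`a--Ascoli theorems, a subsequence has a complete pointed limit $\vPhi_\infty\colon N\to\R^d$. This means that $\vPsi_k\circ j_k\to\vPhi_\infty$ in $C^\infty_{\mathrm{loc}}$, for embeddings $j_k$ of an exhaustion of $N$. In particular, $\Er_n(\vPhi_\infty)\leq\Lambda$.

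For a fixed compact set $K$, we use a cut-off function to make $\vPsi_k\circ j_k$ equal to $\vPhi_\infty$ near $K$. For large $k$, this preserves the class and changes the energy by $o(1)$. Letting $K$ grow slowly with $k$, we get the first two properties. If a compactly supported variation decreased $\int L_{\vPhi_\infty}$, the same variation of $\vPsi_k$ would contradict the first property. Finally, $\vPhi_\infty$ is not flat. If it is totally umbilic, it is a covering of a round $n$-sphere, and this covering is trivial.
\end{proof}

\subsection{The ends of the limit}

The next lemma is analogous to Anderson's description of minimal submanifolds of finite total curvature \cite{An}.

\begin{lemma}\label{lm:ends}
Let $\vPhi\colon N\to\R^d$ be complete, connected, non-compact and critical, with $\Er_n(\vPhi)<\infty$. Then $\vPhi$ is proper, $N$ has finitely many ends $N_1,\ldots,N_\nu$, and the following holds.
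\begin{enumerate}
\item For every $k$, the function $q_k=|\vPhi|^{k+1}|\g^k\vII|$ tends to $0$ at infinity.
\item For large $R$, the restriction of $R^{-1}\vPhi$ to $N_i\cap\{R/2\leq|\vPhi|\leq8R\}$ is the graph of a map $v_{R,i}$ over an annular domain in a linear $n$-plane $\Pi_{R,i}$. Moreover, $v_{R,i}\to0$ with all its derivatives as $R\to\infty$.
\item The quantity $I(R)=\sum_{k<m}\int_{\{|\vPhi|>R\}}q_k^2\,|\vPhi|^{-n}$ is finite for large $R$, and
\begin{equation}\label{eq:Hardy}
I(R)\leq C\int_{\{|\vPhi|>R\}}L_{\vPhi} .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Step 1: Decay of the curvature.} Let $\varrho$ be the intrinsic distance to a fixed point $o$, and let $h=\sum_{k<m}|\g^k\vII|^{1/(k+1)}$. Then $h\in L^n(N)$. Suppose that $\varrho(x_j)h(x_j)\geq c>0$ along a divergent sequence. Let $y_j$ maximize $\big(\frac12\varrho(x_j)-\mathrm{dist}(x_j,\cdot)\big)h$, and rescale so that $h(y_j)=1$. Then $h\leq2$ on the ball of radius $c/4$ about $y_j$. So the immersion is near $y_j$ a graph over a ball of fixed radius, with bounded $C^{m+1}$ norm. Lemma \ref{lm:subcritical} bounds the next derivative, hence $h\geq\frac12$ on a smaller ball of fixed radius. These balls leave every compact set, and each carries a definite amount of $\int h^n$. This is impossible, so $\varrho h\to0$. By Lemma \ref{lm:subcritical} at the scale $\varrho$, all the functions $\varrho^{k+1}|\g^k\vII|$ are bounded. By interpolation, they tend to $0$.\\

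\textit{Step 2: Structure of the ends.} Let $c(s)$ be the image under $\vPhi$ of a unit-speed minimizing geodesic from $o$. We have $|(c-sc')'|\leq s|\vII|=o(1)$, so $|c-sc'|=o(s)$ uniformly. Hence $|\vPhi|/\varrho\to1$, and the normal part of $\vPhi$ is $o(|\vPhi|)$. This proves properness and the first assertion. It also shows that $|\vPhi|$ has no critical point outside a compact set. So there are finitely many ends, and each is the product of a closed connected manifold with a half-line.

The Hessian of $\frac12|\vPhi|^2$ is $g+\vII\cdot\vPhi=g+o(1)$. After rescaling by $R^{-1}$, the level set $N_i\cap\{|\vPhi|=R\}$ thus has sectional curvature $1+o(1)$. Its diameter is bounded by Myers' theorem. So the rescaled pieces $N_i\cap\{R/4\leq|\vPhi|\leq16R\}$ subconverge smoothly, and each limit is a covering of an annulus in a linear $n$-plane. This annulus is simply connected because $n\geq3$. The second assertion follows.\\

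\textit{Step 3: A Hardy inequality.} Let $\vPhi^\top$ be the tangential part of $\vPhi$. We have
\[
\mathrm{div}\big(|\vPhi|^{2k+2-n}\vPhi^\top\big)=(2k+2+o(1))\,|\vPhi|^{2k+2-n}.
\]
We multiply by $|\g^k\vII|^2$ and integrate over $\{R<|\vPhi|<R'\}$. The boundary term at $R$ has a favourable sign, and the one at $R'$ tends to $0$ because $q_k\to0$. By Young's inequality, for large $R$,
\[
\int_{\{|\vPhi|>R\}}q_k^2\,|\vPhi|^{-n}\leq4\int_{\{|\vPhi|>R\}}q_{k+1}^2\,|\vPhi|^{-n}.
\]
Since $q_{m-1}^2|\vPhi|^{-n}=|\g^{m-1}\vII|^2$, we get $I(R)\leq C\int_{\{|\vPhi|>R\}}|\g^{m-1}\vII|^2<\infty$. Each term of $P$ has at least four factors, so $\int_{\{|\vPhi|>R\}}|P|=o(1)\,I(R)$. This proves \eqref{eq:Hardy}.
\end{proof}

\section{Existence of minimizers}\label{sec:existence}

In this section, we prove Theorem \ref{th:existence} and Corollary \ref{cor:lambda}.

\begin{proof}[Proof of Theorem \ref{th:existence}]
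We add to $\Cr$ all the immersions equivalent to one of its elements. This affects neither \eqref{eq:coercive}, nor $\beta_0=\inf_\Cr\Wr$, nor the existence of a minimizer. By \eqref{eq:coercive} and Lemma \ref{lm:coercive}, the number $\beta_0$ is finite, and $\Er_n$ is bounded on the $\R^d$-valued elements of each sublevel set of $\Wr$ in $\Cr$.

We apply Proposition \ref{pr:limit} to a minimizing sequence. We obtain $\vPsi_k\in\Cr$ with $\Wr(\vPsi_k)\to\beta_0$, and a limit $\vPhi_\infty\colon N\to\R^d$. If $N$ is compact, then $\vPsi_k$ is a reparametrization of $\vPhi_\infty$ for large $k$, and so it is a minimizer. We now assume that $N$ is not compact. Then $\vPhi_\infty$ contains a disc $\vXi_1$ that is not umbilic at its centre, and Lemma \ref{lm:ends} applies. After a translation, $0\notin\vPhi_\infty(N)$.

We truncate the ends as follows. Choose planes $\Pi_{R,i}$ as in Lemma \ref{lm:ends}, and affine maps $\ell_{R,i}\colon\Pi_{R,i}\to\Pi_{R,i}^\perp$ that tend to $0$ as $R\to\infty$. In the coordinates rescaled by $R^{-1}$, replace the part of $N_i$ beyond $\{|y|=1\}$ by the graph of
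\[
(1-\chi)\,v_{R,i}+\chi\,\ell_{R,i}\qquad\text{over }\{|y|\geq1\}.
\]
The new ends are flat. Adding one point to each of them, we obtain a closed immersion $\vPhi^R$ into $\s^d$.

\begin{claim}\label{cl:truncation}
For any such choice, $\Wr(\vPhi^R)$ is the integral of $L$ over the part of $\vPhi^R$ in $\R^d$. Moreover, $\vPhi^R\in\Cr$ for all large $R$, and
\[
\lim_{R\to\infty}\Wr(\vPhi^R)=\int_NL_{\vPhi_\infty}=\beta_0 .
\]
\end{claim}

\begin{proof}
Given $R$, take $k$ such that $\Wr(\vPsi_k)\leq\beta_0+\frac1R$ and $\vPsi_k$ contains the restriction of $\vPhi_\infty$ to $\{|\vPhi_\infty|\leq8R\}$. Let $\tilde\chi$ be a fixed cut-off function, equal to $\chi$ on $\B_4$ and to $0$ outside $\B_5$. In $\vPsi_k$, we replace each $v_{R,i}$ by $(1-\tilde\chi)v_{R,i}+\tilde\chi\,\ell_{R,i}$. We obtain $\vTheta^R\in\Cr$ with $\Wr(\vTheta^R)\to\beta_0$.

The immersion $\vTheta^R$ contains $\nu$ flat annuli, each of which contains a round $(n-1)$-sphere around its hole. These spheres separate, by the assumption on $\Sigma$. Splitting along all of them, we obtain $\vPhi^R$ and $\nu$ closed immersions $\vTheta^R_1,\ldots,\vTheta^R_\nu$ into $\R^d$. Each $\vTheta_i^R$ is a piece of $\vTheta^R$ closed by a flat disc. By Lemma \ref{lm:local},
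\begin{equation}\label{eq:decomposition}
\Wr(\vPhi^R)=\Wr(\vTheta^R)-\sum_i\Wr(\vTheta_i^R).
\end{equation}
As $L$ vanishes on flat pieces, this is the integral of $L$ over the finite part of $\vPhi^R$. It converges to $\int_NL_{\vPhi_\infty}$.

Fix $i$. The immersion $\vTheta^R$ splits along the $i$-th sphere into $\vTheta_i^R$ and an immersion $\vec\Gamma_i^R$ that contains $\vXi_1$. Since $\Er_n(\vTheta^R_i)\leq\Er_n(\vTheta^R)\leq C$, the energies of these two immersions are bounded, and so is the Euler characteristic of the domain of $\vTheta^R_i$. The functional $\Wr-\eps_0\,\Ur$ is again a generalized Willmore energy satisfying \eqref{eq:normalization}. Applying \eqref{eq:subadditive} to it and using \eqref{eq:coercive}, we get
\[
\eps_0\,\Ur(\vPsi)\leq\Wr(\vPsi)+C\qquad\text{for all }\vPsi\sim\vTheta_i^R,
\]
with $C$ independent of $R$. By Lemma \ref{lm:coercive}, the assumptions of Proposition \ref{pr:limit} hold for $\vTheta_i^{R_j}$, along any sequence $R_j\to\infty$. Passing to a subsequence, we obtain $\vPsi_j'\sim\vTheta_i^{R_j}$ with $\Wr(\vPsi_j')-\beta(\vTheta_i^{R_j})\to0$, and a second limit.

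Suppose that this second limit has a non-umbilic point. Then $\vPsi'_j$ contains, for large $j$, a fixed disc $\vXi_2$ that is not umbilic at its centre. Proposition \ref{pr:strict} gives $\tau>0$, independent of $j$, such that
\[
\beta_0\leq\Wr(\vec\Gamma_i^{R_j})+\Wr(\vPsi_j')-\tau\leq\Wr(\vTheta^{R_j})-\tau+o(1)=\beta_0-\tau+o(1).
\]
This is absurd. So the second limit is a round sphere, and so is $\vPsi_j'$ for large $j$. The numbers $\beta(\vTheta^{R_j}_i)$ are then all equal to the infimum in the class of the round sphere. They tend to $0$ by \eqref{eq:normalization}, so they vanish. In particular, $\Wr(\vTheta_i^{R_j})\geq0$.

Along a further subsequence, this holds for every $i$. Removing the spherical summands one at a time with Lemma \ref{lm:slide}, we get $\vPhi^{R_j}\sim\vTheta^{R_j}$. So $\vPhi^{R_j}\in\Cr$, and \eqref{eq:decomposition} gives $\beta_0\leq\Wr(\vPhi^{R_j})\leq\beta_0+o(1)$. Since the sequence $R_j$ was arbitrary, the claim follows.
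\end{proof}

No topology and no energy are therefore lost in the limit. It remains to show that the ends close up smoothly.

\begin{claim}\label{cl:decay}
There is $\gamma\in(0,1)$ such that each end $N_i$ is, outside a compact set, the graph of a map $v_i$ over the exterior of a ball in a linear plane $\Pi_i$, with $|D^jv_i(y)|\leq C_j|y|^{1-\gamma-j}$ for all $j\geq0$.
\end{claim}

\begin{proof}
We choose $\ell_{R,i}$ such that $v_{R,i}-\ell_{R,i}$ and its gradient have mean zero on $\{1\leq|y|\leq5\}$. As $v_{R,i}$ is small in $C^{m+1}$, the Poincar\'e inequality on this annulus gives
\[
\|v_{R,i}-\ell_{R,i}\|^2_{W^{m+1,2}}\leq C\|D^2v_{R,i}\|^2_{W^{m-1,2}}\leq C\big(I(R/2)-I(8R)\big).
\]
By Claim \ref{cl:truncation} and \eqref{eq:graph}, we have for large $R$
\[
\int_NL_{\vPhi_\infty}=\beta_0\leq\Wr(\vPhi^R)\leq\int_{\{|\vPhi_\infty|\leq R/2\}}L_{\vPhi_\infty}+C\big(I(R/2)-I(8R)\big).
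\]
Together with \eqref{eq:Hardy}, this gives $I(R/2)\leq C\big(I(R/2)-I(8R)\big)$, that is, $I(8R)\leq(1-C^{-1})I(R/2)$. Hence $I(R)\leq CR^{-4\gamma}$ for some $\gamma\in(0,1)$. All the $q_k$ are bounded, so interpolation on dyadic annuli yields $q_k\leq C_k|\vPhi_\infty|^{-\gamma}$ for every $k$.

In particular, $|\vII|\leq C|\vPhi_\infty|^{-1-\gamma}$. So the tangent plane converges along $N_i$ to a plane $\Pi_i$, at the rate $|\vPhi_\infty|^{-\gamma}$. By the second part of Lemma \ref{lm:ends}, the end is a single graph over $\Pi_i$, and the estimates follow.
\end{proof}

We now define $\vPhi^R$ with the choice $\Pi_{R,i}=\Pi_i$ and $\ell_{R,i}=0$, and we apply the inversion $\iota$. The image of the graph of a map $v$ is parametrized by
\[
x\mapsto\frac{x+w(x)}{1+|w(x)|^2/|x|^2},\qquad w(x)=|x|^2\,v(\iota(x)).
\]
By Claim \ref{cl:decay}, each end of $\iota\circ\vPhi_\infty$ is thus the graph of a map $u$ over a small punctured ball in $\Pi_i$. The corresponding part of $\iota\circ\vPhi^R$ is the graph of a smooth map $u_R$ over the whole ball. We have $u_R=u$ for $|x|\geq1/R$, and
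\begin{equation}\label{eq:puncture}
|D^ju(x)|+|D^ju_R(x)|\leq C_j|x|^{1+\gamma-j}\qquad\text{uniformly in }R .
\end{equation}
Let $\psi$ be smooth and compactly supported in the ball. Replacing $u_R$ by $u_R+\psi$ preserves the regular homotopy class, so
\[
\beta_0\leq\Wr(\vPhi^R)+J(u_R+\psi)-J(u_R).
\]
By \eqref{eq:graph} and \eqref{eq:puncture}, the integrands are dominated by $C|x|^{2\gamma-n}$. Letting $R\to\infty$, we obtain $J(u)\leq J(u+\psi)$. So $u$ solves \eqref{eq:EL} across the puncture. It satisfies \eqref{eq:Morrey} by \eqref{eq:puncture}, and Lemma \ref{lm:subcritical} shows that it is smooth.

Thus $\iota\circ\vPhi_\infty$ extends to a closed immersion $\vPhi_*$, whose domain is $N$ with one point added to each end. Interpolating linearly between $u$ and $u_R$, we see that $\vPhi_*\sim\vPhi^R$, so $\vPhi_*\in\Cr$. By dominated convergence, $\Wr(\vPhi_*)=\lim\Wr(\vPhi^R)=\beta_0$. This proves the existence of a minimizer. Every minimizer is critical, hence analytic in graph coordinates by Lemma \ref{lm:subcritical}.

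Finally, let $\vPhi\in\I_{m-1,2}(\Sigma;\R^d)$. We mollify $\vPhi$ in charts and patch the results with a partition of unity. This gives smooth maps $\vPhi_\delta\to\vPhi$ in $W^{m+1,2}$. As in \cite{SU}, the Poincar\'e inequality for $d\vPhi\in W^{1,n}$ shows that the distance from $d\vPhi_\delta(x)$ to the essential range of $d\vPhi$ near $x$ tends to $0$ uniformly. So the $\vPhi_\delta$ are immersions with uniformly equivalent metrics. By H\"older's inequality and dominated convergence, $\Wr(\vPhi_\delta)\to\Wr(\vPhi)$. Hence weak immersions and smooth immersions give the same infimum.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lambda}]
Let $\lambda_*$ be the infimum of the numbers $\lambda$ for which $\Wr+\lambda\,\Ur$ is bounded from below on $\Cr$. By Lemma \ref{lm:coercive}, we have $\lambda_*\leq\lambda_0$. For $\lambda>\lambda_*$, the generalized Willmore energy $\Wr+\lambda\,\Ur$ satisfies \eqref{eq:coercive}, and Theorem \ref{th:existence} applies.
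\end{proof}

\begin{thebibliography}{99}
\bibitem{Ad} D. R. Adams. A note on Riesz potentials. \emph{Duke Math. J.} 42 (1975).
\bibitem{An} M. T. Anderson. The compactification of a minimal submanifold in Euclidean space by the Gauss map. IH\'ES preprint, 1984.
\bibitem{BK} M. Bauer and E. Kuwert. Existence of minimizing Willmore surfaces of prescribed genus. \emph{Int. Math. Res. Not.} (2003).
\bibitem{BLMR} Y. Bernard, T. Lan, D. Martino and T. Rivi\`ere. The regularity of critical points to scale-invariant curvature energies in dimension 4. Preprint, 2025.
\bibitem{BGW} S. Blitz, A. R. Gover and A. Waldron. Generalized Willmore energies, $Q$-curvatures, extrinsic Paneitz operators, and extrinsic Laplacian powers. \emph{Commun. Contemp. Math.} 26 (2024).
\bibitem{CM} M. Costabel and A. McIntosh. On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains. \emph{Math. Z.} 265 (2010).
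\bibitem{DK} H. Dong and D. Kim. On the $L_p$-solvability of higher order parabolic and elliptic systems with BMO coefficients. \emph{Arch. Ration. Mech. Anal.} 199 (2011).
\bibitem{GR} C. R. Graham and N. Reichert. Higher-dimensional Willmore energies via minimal submanifold asymptotics. \emph{Asian J. Math.} 24 (2020).
\bibitem{Gu} J. Guven. Conformally invariant bending energy for hypersurfaces. \emph{J. Phys. A} 38 (2005).
\bibitem{Ha} R. S. Hamilton. Three-manifolds with positive Ricci curvature. \emph{J. Differential Geom.} 17 (1982).
\bibitem{KL} E. Kuwert and Y. Li. $W^{2,2}$-conformal immersions of a closed Riemann surface into $\R^n$. \emph{Comm. Anal. Geom.} 20 (2012).
\bibitem{KS} E. Kuwert and R. Sch\"atzle. Gradient flow for the Willmore functional. \emph{Comm. Anal. Geom.} 10 (2002).
\bibitem{Ma} C. Mantegazza. Smooth geometric evolutions of hypersurfaces. \emph{Geom. Funct. Anal.} 12 (2002).
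\bibitem{MR1} D. Martino and T. Rivi\`ere. Construction of harmonic coordinates for weak immersions. arXiv:2510.10601, 2025.
\bibitem{MR2} D. Martino and T. Rivi\`ere. Weak immersions with second fundamental form in a critical Sobolev space. Preprint, 2025.
\bibitem{Mo} C. B. Morrey. On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations, I. \emph{Amer. J. Math.} 80 (1958).
\bibitem{ON} R. O'Neil. Convolution operators and $L(p,q)$ spaces. \emph{Duke Math. J.} 30 (1963).
\bibitem{Ri08} T. Rivi\`ere. Analysis aspects of Willmore surfaces. \emph{Invent. Math.} 174 (2008).
\bibitem{Ri14} T. Rivi\`ere. Variational principles for immersed surfaces with $L^2$-bounded second fundamental form. \emph{J. Reine Angew. Math.} 695 (2014).
\bibitem{SU} R. Schoen and K. Uhlenbeck. Boundary regularity and the Dirichlet problem for harmonic maps. \emph{J. Differential Geom.} 18 (1983).
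\bibitem{Si} L. Simon. Existence of surfaces minimizing the Willmore functional. \emph{Comm. Anal. Geom.} 1 (1993).
\bibitem{WY} N. Wu and Z. Yan. Energy reduction for fourth order Willmore energy. Preprint, 2025.
\bibitem{Zh} Y. Zhang. Graham--Witten's conformal invariant for closed four dimensional submanifolds. \emph{J. Math. Study} 54 (2021).
\end{thebibliography}

\end{document}
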